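\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\twocom}{_{2}^{\wedge}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rank}{\operatorname{rank}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prob}[Thm]{Problem}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}

\title[Polynomial mod-2 cohomology and maximal 2-tori]
{Polynomial mod-2 cohomology is characterized by conjugacy of maximal 2-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact connected Lie group $G$ has polynomial $H^*(BG;\F_2)$ if and only if its
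maximal elementary abelian $2$-subgroups are conjugate, and we list these groups. This settles the
remaining case of Steenrod's problem on polynomial cohomology rings over $\F_2$, and determines up
to $2$-completion all spaces with such cohomology.
\end{abstract}

\maketitle

\section{Introduction}

In 1960 Steenrod asked which graded polynomial algebras are cohomology rings of spaces \cite{S}.
His question guided much of the later work on finite loop spaces, from the examples of Clark and
Ewing \cite{CE} and the algebraic restrictions of Adams and Wilkerson \cite{AW} to the $p$-compact
groups of Dwyer and Wilkerson \cite{DW2}. By the \emph{type} of a graded polynomial algebra we
mean the multiset of degrees of its generators. Throughout, these are positive and finite in
number.

\begin{Prob}\label{problem}
Given a commutative ring $R$, list the types of the polynomial $R$-algebras which are isomorphic to
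$H^*(Y;R)$ for some space $Y$.
\end{Prob}

Notbohm solved the problem for $R=\F_p$ with $p$ odd \cite{N1}. Andersen and Grodal solved it for
generators of even degree, over any Noetherian ring of finite Krull dimension \cite{AG1}. A
generator of odd degree forces $2=0$ in $R$, and in that case the known answer is incomplete.

The best result over $\F_2$ is \cite[Theorem 1.4]{AG2}, which rests on the classification of
$2$-compact groups (\cite{AG2}, \cite{M}). It says that a realizable type is a union of copies of
$\{1\}$, $\{2\}$ and $\{8,12,14,15\}$ with the type of a polynomial algebra $H^*(BG;\F_2)$, where
$G$ is a compact connected Lie group with finite center. We shall call a compact Lie group $G$
\emph{polynomial} if $H^*(BG;\F_2)$ is a polynomial algebra. Kono found the simple polynomial
groups \cite{K}. If all generators have degree at least $3$, one may take $G$ simply connected,
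hence a product of simple groups, and Andersen and Grodal obtain an explicit list. Once degree $2$
is allowed, one has to consider arbitrary central quotients of products of simple groups, and the
list is left open in \cite{AG2}.

The general case does not follow formally from the simple one. Write
$$ PSp(n_1,\dots,n_k)=\big(Sp(n_1)\times\dots\times Sp(n_k)\big)/\{\pm(1,\dots,1)\}. $$
It turns out that $PSp(1,4)$ is polynomial although its quotient $PSp(4)$ is not, and that
$PSp(2,2)$ is not polynomial although $Sp(2)$ and $PSp(2)=SO(5)$ both are.

An elementary abelian $p$-subgroup will be called a \emph{$p$-torus}. For odd $p$ it follows from
work of Borel \cite{B2} that a connected $G$ has polynomial $H^*(BG;\F_p)$ exactly when its maximal
$p$-tori are conjugate, and they then lie in maximal tori. At $p=2$ the last assertion fails, as
$SO(3)$ shows. In this paper we prove that the conjugacy criterion nevertheless remains true, and
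we find all groups which satisfy it.

\begin{Thm}\label{main}
For a compact connected Lie group $G$ the following are equivalent.
\begin{enumerate}
\item $H^*(BG;\F_2)$ is a polynomial algebra.
\item $H^*(BG;\F_2)$ is an integral domain.
\item All maximal $2$-tori of $G$ are conjugate.
\item $G$ is a direct product of groups of the following kinds:
\begin{enumerate}
\item groups whose simple factors have type $A$ or $C$ and whose fundamental group has no
$2$-torsion (tori included);
\item $SO(n)$, $Spin(7)$, $Spin(8)$, $Spin(9)$, $G_2$ and $F_4$;
\item $PSp(n_1,\dots,n_k)$ with $k\ge1$ and $n_1$ odd.
\end{enumerate}
\end{enumerate}
\end{Thm}
\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by a theorem of Quillen recalled in Section
\ref{tools}. If (3) holds, every $2$-torus is conjugate into the centralizer of the $2$-torsion
subgroup $E_T$ of a maximal torus. In Section \ref{centralizer} we compute this centralizer from
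the maximal torus normalizer. In Section \ref{nontoral} we show that it is too small to contain
all $2$-tori unless (4) holds (Proposition \ref{necessary}). Finally, the groups in (4) are shown
to be polynomial in Section \ref{cohomology} (Proposition \ref{sufficient}).
\end{proof}

The method comes from Vavpeti\v c and Viruel's proof that $Sp(n)$ is determined as a $2$-compact
group by its maximal torus normalizer \cite[Section 4]{VV}. They read off the centralizer of $E_T$
from the normalizer, show that it captures every $2$-torus, and deduce that the cohomology is
polynomial. We run this argument backwards, for an unknown group. The lattice arguments of Section
\ref{centralizer} are close to those of Dwyer and Wilkerson on product splittings \cite{DW4} and on
reflections which are trivial mod $2$ \cite{DW5}. The study of $2$-tori inside the normalizer goes
back to Borel and Serre \cite{BS}. The nontoral subgroups that we use are classical (see
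\cite{G} and \cite{Y}). We need neither their classification nor Kono's list.

Generators of degree $1$ require disconnected groups. We prove in Section \ref{components} that (1)
and (2) are still equivalent when $\pi_0G$ is a $2$-group, and we find all polynomial groups of
that kind. The hypotheses cannot be dropped: $\Z/4$ satisfies (3) but not (2), and the alternating
group $A_4$ satisfies (2) but not (1). Together with the classification of $2$-compact groups, this
gives all spaces with polynomial cohomology, with no assumption on the fundamental group. Below,
$DI(4)$ is the exotic $2$-compact group of \cite{DW1}.

\begin{Thm}\label{spaces}
A space $Y$ has polynomial mod-$2$ cohomology if and only if there is a mod-$2$ homology
equivalence
$$ Y\longrightarrow B(G\rtimes\pi)\twocom\times BDI(4)^s, $$
where $s\ge0$, $G$ is as in Theorem \ref{main}(4), and $\pi$ is an elementary abelian $2$-group
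which acts on $G$ fixing a maximal $2$-torus pointwise.
\end{Thm}

The answer to Problem \ref{problem} in characteristic $2$ is then as follows.

\begin{Thm}\label{types}
Let $R$ be a nonzero commutative ring in which $2=0$. A graded polynomial $R$-algebra is the
cohomology of a space if and only if its type is a union, with repetitions allowed, of types from
this table.
$$
\begin{array}{ll|ll}
\Z/2 & \{1\} & G_2 & \{4,6,7\}\\
S^1 & \{2\} & Spin(7) & \{4,6,7,8\}\\
SU(n),\ n\ge2 & \{4,6,\dots,2n\} & Spin(8) & \{4,6,7,8,8\}\\
Sp(n),\ n\ge2 & \{4,8,\dots,4n\} & Spin(9) & \{4,6,7,8,16\}\\
SO(n),\ n\ge3 & \{2,3,\dots,n\} & F_4 & \{4,6,7,16,24\}\\
PSp(n),\ n\ge3\text{ odd} & \{2,3,8,12,\dots,4n\} & DI(4) & \{8,12,14,15\}
\end{array}
$$
\end{Thm}

{\bf Notation.} We abbreviate $H^*(Y;\F_2)$ to $H^*Y$ and write $P(Y)$ for its Poincar\'e series.
Spaces are CW-complexes up to homotopy, $Y\twocom$ is the Bousfield--Kan $2$-completion \cite{BK},
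and $\Z_2$ is the ring of $2$-adic integers. From now on $G$ is a compact connected Lie group with
maximal torus $T$, Weyl group $W$ and lattice $L=\pi_1T$. We put
$E_T=\{t\in T\mid t^2=1\}\cong L/2L$. A subgroup of $G$ is \emph{toral} if it lies in some maximal
torus, and $G$ is \emph{simple} if its Lie algebra is.

\section{The tools}\label{tools}

This section lists the published results on which the proofs depend. Standard structure theory of
compact Lie groups can be found in \cite{Bo}.

\begin{itemize}
\item {\bf Root data \cite[\S4]{Bo}:} The group $G$ is determined by the lattice $L$, the action of
$W$ and the coroots, and every integral root datum arises in this way. The coroot $b$ of a
reflection $\sigma$ satisfies
$$ (1-\sigma)L\subset\Z b\subset\ker(1+\sigma). $$
The group $\Out(G)$ is the automorphism group of the root datum modulo $W$, and
$\Aut(G)\to\Out(G)$ splits.

\item {\bf Toral subgroups \cite[\S2]{Bo}:} A maximal torus of $G$ meets a closed connected normal
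subgroup $N$ in a maximal torus of $N$. So a subgroup of $N$ is toral in $N$ if and only if it is
toral in $G$. Under a finite connected covering $\widetilde G\to G$, maximal tori pull back to
maximal tori. So a subgroup of $\widetilde G$ is toral if and only if its image is.

\item {\bf Torsion \cite{B2}:} Every $2$-torus of $G$ is toral if and only if $H^*(G;\Z)$ has no
$2$-torsion, and this holds if and only if $G$ is of kind (a) in Theorem \ref{main}. In that case
$H^*BG$ is polynomial, of the same type as $H^*(BG;\Q)$.

\item {\bf Known cohomology rings \cite{B1}, \cite{Q2}, \cite{DW1}:} The classifying spaces of
$SO(n)$, $Spin(7)$, $Spin(8)$, $Spin(9)$, $G_2$, $F_4$ and $DI(4)$ have polynomial mod-$2$
cohomology, of the types shown in Theorem \ref{types}.

\item {\bf Quillen's theorem \cite{Q1}:} Let $\Gamma$ be a compact Lie group. The algebra
$H^*B\Gamma$ is finitely generated, and $H^*BK$ is a finite module over it for every closed
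subgroup $K$. The assignment $E\mapsto\ker(H^*B\Gamma\to H^*BE)$ is a bijection from conjugacy
classes of maximal $2$-tori to minimal primes. Hence, if $H^*B\Gamma$ is a domain, all maximal
$2$-tori $E$ are conjugate and $H^*B\Gamma\to H^*BE$ is injective.

\item {\bf Polynomial subalgebras \cite[\S4.3, \S6.2]{Be}:} Suppose that a graded polynomial
algebra over a field is a finite module over a graded subalgebra. Then the subalgebra is polynomial
if and only if the module is free. The type of a polynomial algebra is determined by its
Poincar\'e series.

\item {\bf Connected $2$-compact groups \cite[Theorems 1.1, 1.2]{AG2}:} A connected $2$-compact
group $X$ is determined by its $\Z_2$-root datum $\mathbf D$. This consists of a finite reflection
group $W$ on a $\Z_2$-lattice, together with a coroot line $\Z_2b_\sigma$ for each reflection
$\sigma$. The group of homotopy classes of self-equivalences of $BX$ is
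$\Out(\mathbf D)=\Aut(\mathbf D)/W$. Moreover $BX\simeq BG\twocom\times BDI(4)^s$ for some $G$ and
$s$. For $DI(4)$ one has $\Out(\mathbf D)=\Z_2^\times/\{\pm1\}$ (see also \cite{N2}).

\item {\bf Extensions \cite[Theorems 1.2, 1.3]{AG2}, \cite{DW3}:} Let $\pi$ be a finite $2$-group
and $X$ as above. A fibration over $B\pi$ with fiber $BX$ has a monodromy $\pi\to\Out(\mathbf D)$.
Two fibrations with the same monodromy differ by twisting with a class in $H^2(\pi;\breve Z)$,
through the action of $B\breve Z$ on $BX$. Here $\breve Z$ is the discrete center of $X$, which for
$X=G\twocom\times DI(4)^s$ is the $2$-power torsion subgroup of the center of $G$.
\end{itemize}

The last two items are used only in Sections \ref{homotopy} and \ref{steenrod}.

\section{The centralizer of $E_T$}\label{centralizer}

We call $G$ \emph{indecomposable} if it is nontrivial and is not a direct product of two nontrivial
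closed subgroups. The first step towards Theorem \ref{main} is the following proposition.

\begin{Prop}\label{cent}
Let $G$ be indecomposable and not isomorphic to any $SO(n)$ or $Sp(n)$.
\begin{enumerate}
\item If $-1\notin W$, then $C_G(E_T)=T$.
\item If $-1\in W$, then $C_G(E_T)=T\cup T\theta$, where $\theta\in N_G(T)$ represents $-1$.
\end{enumerate}
\end{Prop}

The Weyl group of $C_G(E_T)$ is the normal subgroup
$$ W(2)=\ker\big(W\to\GL(L/2L)\big) $$
of $W$. We determine it in three lemmas, the first of which is essentially due to Minkowski.

\begin{Lem}\label{diagonal}
Let $U$ be a finite group of automorphisms of a lattice $L$ which acts trivially on $L/2L$. Then
$U$ is an elementary abelian $2$-group, and $L$ is the direct sum of the simultaneous eigenlattices
of $U$.
\end{Lem}
\begin{proof}
If $w\in U$, then $w^2\equiv1$ mod $4$. The congruence subgroup of level $4$ is torsion free, so
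$w^2=1$. Therefore the operators $(1\pm w)/2$, for $w\in U$, are commuting idempotents. They
preserve $L$ because $w\equiv1$ mod $2$.
\end{proof}

\begin{Lem}\label{split}
If $G$ is indecomposable, then $L$ is not a direct sum of two nonzero $W$-invariant sublattices.
\end{Lem}
\begin{proof}
Given such a decomposition, each reflection acts trivially on one summand. Its root vanishes on
that summand and its coroot lies in the other one. So the root datum is a direct sum, and $G$ is a
direct product.
\end{proof}

\begin{Lem}\label{level2}
If $G$ is indecomposable and $W(2)\not\subset\{\pm1\}$, then $G$ is isomorphic to some $SO(n)$ or
$Sp(n)$.
\end{Lem}
\begin{proof}
By Lemma \ref{diagonal}, $L$ is the direct sum of at least two nonzero eigenlattices of $W(2)$. If
$W(2)$ were central in $W$, they would be $W$-invariant, contrary to Lemma \ref{split}. So there is
an irreducible factor $W_1$ of $W$ with $U=[W(2),W_1]\ne1$. The group $U$ is normal in $W$ and
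lies in $W(2)\cap W_1$. By Lemma \ref{diagonal} we have $L=L^U\oplus L'$, where $L'\ne0$ is the sum
of the nontrivial eigenlattices of $U$. Both summands are $W$-invariant, hence $L=L'$. But $L'$
lies in the reflection representation of $W_1$. Thus $W=W_1$ acts irreducibly on $L\otimes\R$.

It follows that $W$ permutes the nonzero eigenlattices of $W(2)$ transitively. In particular some
reflection $\sigma$ carries one of them to a different one. The map $1-\sigma$ has rank one and is
injective on that eigenlattice. So this eigenlattice has rank one, and so do all the others. Hence
$L$ has a basis $e_1,\dots,e_r$, with $r\ge2$, on which $W$ acts by signed permutations,
transitively on the lines $\Z e_i$.

A signed permutation which is a reflection has $(-1)$-eigenvector $e_i\pm e_j$ or $e_i$. By
transitivity, the pairs $\{i,j\}$ which occur for reflections in $W$ form a connected graph. After
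changing signs of the $e_i$ along a spanning tree, we may assume that $W$ contains the symmetric
group $\Sigma_r$. Since $\Sigma_r$ acts reducibly, $W$ contains a further reflection. Therefore $W$
is $W(D_r)$ or $W(B_r)$ in its standard form.

Finally we use $(1-\sigma)L\subset\Z b\subset\ker(1+\sigma)$. For the reflection with eigenvector
$e_i\pm e_j$, the two outer groups agree and the coroot is that vector, up to sign. For a sign
change the coroot is $\pm e_i$ or $\pm2e_i$, and the same alternative holds for all $i$ by
transitivity. We obtain the root datum of $SO(2r)$, $Sp(r)$ or $SO(2r+1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cent}]
Let $C=C_G(E_T)$, with identity component $C_0$. Then $T$ is a maximal torus of $C_0$, and
$N_C(T)/T=W(2)$. By Lemma \ref{level2}, $W(2)=W\cap\{\pm1\}$. The groups of rank one are $SO(2)$,
$SO(3)$ and $Sp(1)$, so $G$ has rank at least two and $W(2)$ contains no reflection. The Weyl group
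of $C_0$ is a subgroup of $W(2)$ generated by reflections, hence $C_0=T$. As $C$ normalizes $C_0$,
we get $C=N_C(T)$.
\end{proof}

\section{Nontoral $2$-tori}\label{nontoral}

In this section we prove that (3) implies (4) in Theorem \ref{main}. With disconnected groups in
mind, we work with a condition which is formally weaker than (3).

\begin{Defi}
The group $G$ is \emph{$E_T$-controlled} if every $2$-torus of $G$ is conjugate to a subgroup of
$C_G(E_T)$.
\end{Defi}

If the maximal $2$-tori of $G$ are conjugate, then $G$ is $E_T$-controlled, because one of them
contains $E_T$.

\begin{Prop}\label{necessary}
Every $E_T$-controlled group is a direct product of groups of kinds (a), (b) and (c).
\end{Prop}

Direct factors of an $E_T$-controlled group are $E_T$-controlled, so it suffices to treat
indecomposable groups. The groups $SO(n)$ and $Sp(n)$ are on the list, and so are the groups all of
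whose $2$-tori are toral. For the rest of the section we therefore assume that
\begin{equation}\tag{$*$}
\parbox{0.82\textwidth}{$G$ is indecomposable and $E_T$-controlled, has a nontoral $2$-torus, and
is not isomorphic to any $SO(n)$ or $Sp(n)$.}
\end{equation}
Then $C_G(E_T)\ne T$. Proposition \ref{cent} gives $-1\in W$ and $C_G(E_T)=T\cup T\theta$. In
particular $G$ is semisimple, and the Weyl group of each simple factor contains $-1$.

\begin{Lem}\label{half}
At least half of the elements of any nontoral $2$-torus of $G$ are conjugate to $\theta$. The trace
of $\theta$ in the adjoint representation is $-\rank G$.
\end{Lem}
\begin{proof}
A nontoral $2$-torus is conjugate to a subgroup of $T\cup T\theta$ which is not contained in $T$.
Half of this subgroup lies in $T\theta$. Every element of $T\theta$ has the form
$t^2\theta=t\theta t^{-1}$ with $t\in T$. For the trace, note that $\theta$ acts by $-1$ on the Lie
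algebra of $T$ and interchanges opposite root spaces.
\end{proof}

\begin{Lem}\label{nonsimple}
If $G$ is not simple, then $G\cong PSp(n_1,\dots,n_k)$ for some $n_1,\dots,n_k$.
\end{Lem}
\begin{proof}
Let $N$ be a proper closed connected normal subgroup. It centralizes a simple factor of $G$, and so
a nontrivial subtorus of $T$. Hence $\theta\notin N$, and no conjugate of $\theta$ lies in $N$. By
Lemma \ref{half}, every $2$-torus of $N$ is toral in $G$, and therefore in $N$. So $N$ is of kind
(a).

Apply this first to the simple factors. They have type $A$ or $C$, and their Weyl groups contain
$-1$, so they have type $C$ (with $C_1=A_1$). Thus
$$ G=\big(Sp(n_1)\times\dots\times Sp(n_k)\big)/Z,\qquad Z\subset\{\pm1\}^k. $$
Now let $N$ be the image of the product of all factors but the $i$-th. Its fundamental group
consists of the elements of $Z$ whose $i$-th coordinate is $1$. It has no $2$-torsion, so it is
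trivial. Hence the only possible nontrivial element of $Z$ is $(-1,\dots,-1)$. Since $G$ is
indecomposable, $Z\ne1$.
\end{proof}

\begin{Lem}\label{odd}
If $G=PSp(n_1,\dots,n_k)$ satisfies $(*)$, then some $n_i$ is odd.
\end{Lem}
\begin{proof}
Let $\widetilde G=Sp(n_1)\times\dots\times Sp(n_k)$. The scalar matrix with entry the quaternion
$j$ inverts the standard maximal torus, so we may take its image as $\theta$. Thus the lifts to
$\widetilde G$ of any conjugate of $\theta$ have square $-1$.

Suppose that all $n_i$ are even. Embed the dihedral group $D\subset O(2)$ of order $8$ in each
$O(n_i)\subset Sp(n_i)$ by repeating $2\times2$ blocks, and so diagonally in $\widetilde G$. The
image of $D$ in $G$ is $A=D/\{\pm1\}\cong(\Z/2)^2$. It is nontoral, because $D$ is not abelian.
Only one of the four elements of $A$ has lifts of square $-1$. This contradicts Lemma \ref{half}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{necessary}]
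Assume $(*)$. If $G$ is not simple, it is of kind (c) by Lemmas \ref{nonsimple} and \ref{odd}. If
$G$ is simple of type $C$, it is $PSp(n)$ and Lemma \ref{odd} applies again. The groups $G_2$ and
$F_4$ are on the list. Since $-1\in W$, we are left with the cases in which the universal cover
$\widetilde G$ is $Spin(m)$ with $m\ge7$, $E_7$ or $E_8$.

We use the diagonal subgroup $A\cong(\Z/2)^3$ of $G_2\subset Spin(7)$. It acts on $\R^7$ as the sum
of its seven nontrivial characters. In the action on $\R^m$ of a toral $2$-torus of $SO(m)$, every
nontrivial character has even multiplicity. Hence $A$ is nontoral in $Spin(m)$ for all $m\ge7$.
Since $G_2$ has trivial center, $A$ maps injectively to $G$ in each case below.

\smallskip
\emph{The case $\widetilde G=Spin(m)$.} An involution in $SO(m)$ whose $(-1)$-eigenspace has
dimension $a$ has trace
$$ \tfrac12\big((m-2a)^2-m\big) $$
on $\mathfrak{so}(m)=\Lambda^2\R^m$. This equals $-\lfloor m/2\rfloor$ only if $|m-2a|\le1$. Every
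involution of $A$ has $a=4$, so Lemma \ref{half} gives $m\in\{7,8,9\}$.

If $m$ is $7$ or $9$, then $G=Spin(m)$, as $SO(m)$ was excluded. If $m=8$, the three quotients of
$Spin(8)$ by a central subgroup of order $2$ are isomorphic to $SO(8)$ by triality. So $G$ is
$Spin(8)$ or $PSO(8)$. The diagonal subgroup $(\Z/2)^2$ of $SO(3)\subset SO(8)$ is nontoral, by the
multiplicity test above, and embeds in $PSO(8)$. Its involutions have $a=2$, so Lemma \ref{half}
rules out $PSO(8)$.

\smallskip
\emph{The case $\widetilde G=E_7$ or $E_8$.} The subdiagram $D_4$ of the Dynkin diagram gives a
torus $S\subset\widetilde G$ whose centralizer $M$ is connected, with commutator subgroup
$Spin(8)$. We claim that $A\subset Spin(8)$ is nontoral in $\widetilde G$. Otherwise $A$ is a
central subgroup of the identity component of $C_{\widetilde G}(A)$, and so lies in all maximal
tori of that component. One of these tori contains $S$, and it is then a maximal torus of $M$. So
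$A$ would be toral in $M$ and in its normal subgroup $Spin(8)$, which is false.

Every involution of $G_2$ is the central element of a long root $SU(2)$, and this is a root
$SU(2)$ of $Spin(8)$ and of $\widetilde G$. Its centralizer has type $A_1D_6$ in $E_7$ and
$A_1E_7$ in $E_8$. The adjoint traces of the involutions of $A$ are therefore $69-64=5$ and
$136-112=24$ respectively. These differ from $-7$ and $-8$, contrary to Lemma \ref{half}.
\end{proof}

\section{Mod-$2$ cohomology of $BPSp(n_1,\dots,n_k)$}\label{cohomology}

We now show that the groups on the list are polynomial. The following standard lemma lets us pass
to a convenient subgroup.

\begin{Lem}\label{descent}
Let $K$ be a polynomial closed subgroup of a compact Lie group $\Gamma$.
\begin{enumerate}
\item If $H^*BK\to H^*(\Gamma/K)$ is onto, then $\Gamma$ is polynomial and
$P(B\Gamma)=P(BK)/P(\Gamma/K)$.
\item If $\Gamma$ is connected and polynomial, and $H^*B\Gamma\to H^*BK$ is injective, then
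$H^*BK\to H^*(\Gamma/K)$ is onto.
\end{enumerate}
\end{Lem}
\begin{proof}
In (1), the Leray--Hirsch theorem for $\Gamma/K\to BK\to B\Gamma$ shows that $H^*BK$ is free over
$H^*B\Gamma$, on a lift of a basis of $H^*(\Gamma/K)$. Hence $H^*B\Gamma$ is polynomial, with the
stated Poincar\'e series.

In (2), $H^*BK$ is finite over the polynomial subalgebra $H^*B\Gamma$, hence free. As $B\Gamma$ is
simply connected, the Eilenberg--Moore spectral sequence gives
$H^*(\Gamma/K)=H^*BK\otimes_{H^*B\Gamma}\F_2$.
\end{proof}

\begin{Prop}\label{sufficient}
The groups in Theorem \ref{main}(4) are polynomial. For odd $n_1$, the type of
$H^*BPSp(n_1,\dots,n_k)$ is obtained from that of $H^*B(Sp(n_1)\times\dots\times Sp(n_k))$ by
replacing one entry $4$ with the two entries $2$ and $3$.
\end{Prop}
\begin{proof}
By Section \ref{tools} and the K\"unneth theorem, only $G=PSp(n_1,\dots,n_k)$ needs attention; for
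$k=1$ the result is known \cite{K}. Let $\widetilde G$ be the product of the $Sp(n_i)$, and put
$n=n_1+\dots+n_k$. Let $K=Sp(1)^n/\{\pm1\}$ be the image in $G$ of the diagonal matrices. Write
$H^*BSp(1)^n=\F_2[x_1,\dots,x_n]$, with $|x_i|=4$.

For $2\le i\le n$, projection on the first and $i$-th coordinates gives a representation
$$ K\longrightarrow \big(Sp(1)\times Sp(1)\big)/\{\pm1\}=SO(4). $$
Let $y_i\in H^4BK$ be its top Stiefel--Whitney class. It pulls back to $x_1+x_i$ on $BSp(1)^n$.
Projection on the first coordinate gives an extension $Sp(1)^{n-1}\to K\to SO(3)$, and
$y_2,\dots,y_n$ restrict to polynomial generators of $H^*BSp(1)^{n-1}$. Hence
$$ H^*BK=\F_2[w_2,w_3,y_2,\dots,y_n]. $$

The space $G/K=\widetilde G/Sp(1)^n$ is a product of quaternionic flag manifolds, and the map
$G/K\to BK$ factors through $BSp(1)^n$. The ring $H^*(G/K)$ is generated by the $x_i$, and
$x_1+\dots+x_{n_1}=0$ holds in it. Since $n_1$ is odd, in this ring we have
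$$ y_2+\dots+y_{n_1}=(n_1-1)x_1+x_2+\dots+x_{n_1}=x_1 . $$
(If $n_1=1$, both sides are zero.) Thus all the $x_i$ lie in the image of $H^*BK$. By Lemma
\ref{descent}(1), $G$ is polynomial and
$$ P(BG)=\frac{P(BK)}{P(BSp(1)^n)}\,P(B\widetilde G)
=\frac{1-t^4}{(1-t^2)(1-t^3)}\,P(B\widetilde G). $$
This determines the type.
\end{proof}

\section{The group of components}\label{components}

With Theorem \ref{main} proved, we turn to disconnected groups.

\begin{Thm}\label{disconnected}
Let $\Gamma$ be a compact Lie group with identity component $G$, and suppose that $\pi_0\Gamma$ is
a $2$-group. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is polynomial.
\item $H^*B\Gamma$ is an integral domain.
\item $G$ is as in Theorem \ref{main}(4), and $\Gamma=G\rtimes\pi$ for an elementary abelian
$2$-group $\pi$ which fixes a maximal $2$-torus of $G$ pointwise.
\end{enumerate}
\end{Thm}

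We first describe the centralizer of a maximal $2$-torus.

\begin{Lem}\label{spheres}
Let $G$ be connected and polynomial, and let $E$ be a maximal $2$-torus. Then $C_G(E)$ is a direct
product of copies of $\Z/2$, $S^1$ and $Sp(1)$.
\end{Lem}
\begin{proof}
A maximal $2$-torus of a direct product is a product of maximal $2$-tori, and condition (3) of
Theorem \ref{main} passes to direct factors. So we may assume that $G$ is indecomposable, and we
may choose any maximal $2$-torus. For $SO(2)$ there is nothing to prove. For $SO(n)$ with $n\ge3$,
and for $Sp(n)$, take the diagonal matrices with entries $\pm1$. Their centralizers are $E$ and
$Sp(1)^n$ respectively.

For the other groups choose $E\supset E_T$ and use Proposition \ref{cent}. If $E\ne E_T$, then $E$
contains an element which inverts $T$, and the centralizer of this element in $T\cup T\theta$ is
$E$. If $E=E_T$, then all $2$-tori are toral and $G$ is of kind (a). A group of kind (a) with
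$-1\in W$ is a product of symplectic groups. So $-1\notin W$ and $C_G(E)=T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disconnected}]
Clearly (1) implies (2).

Assume (2), and let $E\supset E_T$ be a maximal $2$-torus of $\Gamma$. By Quillen's theorem, any
$2$-torus $A$ of $G$ lies in $\gamma E\gamma^{-1}$ for some $\gamma\in\Gamma$. So $A$ centralizes
the $2$-torsion subgroup of $\gamma T\gamma^{-1}$. This torus is conjugate to $T$ in $G$. Hence $G$
is $E_T$-controlled, and Proposition \ref{necessary} applies. Moreover $|A|\le|E\cap G|$, so
$E\cap G$ is a maximal $2$-torus of $G$.

Quillen's theorem also shows that
$$ \Hom(\pi_0\Gamma,\F_2)=H^1B\Gamma\longrightarrow H^1BE $$
is injective. Thus the image of $E$ lies in no subgroup of index $2$ of the $2$-group
$\pi_0\Gamma$, and $E$ maps onto $\pi_0\Gamma$. Any complement $\pi$ of $E\cap G$ in $E$ now gives
(3).

Assume (3). Let $E$ be a maximal $2$-torus of $G$ fixed pointwise by $\pi$, and put $C=C_G(E)$. By
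Lemma \ref{spheres},
$$ C=A\times S\times Sp(1)^c, $$
with $A$ elementary abelian and $S$ a torus. By maximality, $E$ contains every involution of $C$.
Hence $\pi$ acts trivially on $A$. It permutes the factors $Sp(1)$ and fixes their centers, so it
preserves each of them. It preserves $S$, which is the identity component of the center of $C$, and
fixes the involutions in $S$. By Lemma \ref{diagonal}, $S$ is a product of $\pi$-invariant circles.

So $C$ is a product of $\pi$-invariant factors $F$, each of which is the unit sphere in $\R$,
$\mathbb C$ or $\mathbb H$. Every automorphism of $F$ extends uniquely to an automorphism of that
real algebra. Therefore $F\rtimes\pi$ acts linearly on the algebra, with $F$ acting by left
multiplication. The top Stiefel--Whitney class of this representation restricts to the polynomial
generator of $H^*BF$. Pulling these classes back to $C\rtimes\pi$, we see that
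$H^*B(C\rtimes\pi)\to H^*BC$ is onto. As $H^*BC$ is polynomial, the Leray--Hirsch theorem gives an
isomorphism of algebras
$$ H^*B(C\rtimes\pi)\cong H^*B\pi\otimes H^*BC . $$
In particular $C\rtimes\pi$ is polynomial.

The algebra $H^*BG$ injects into $H^*BE$, hence into $H^*BC$. By Lemma \ref{descent}(2), the map
$H^*BC\to H^*(G/C)$ is onto. Since $\Gamma/(C\rtimes\pi)=G/C$, Lemma \ref{descent}(1) applies to
$C\rtimes\pi\subset\Gamma$ and gives (1).
\end{proof}

\section{From spaces to Lie groups}\label{homotopy}

In this section we prove Theorem \ref{spaces}. The first lemma is the usual reduction to
$2$-compact groups, as in the proof of \cite[Theorem 1.4]{AG2}.

\begin{Lem}\label{reduction}
Let $H^*Y$ be polynomial and let $\pi=H_1(Y;\F_2)$. There is a mod-$2$ homology equivalence from
$Y$ to the total space of a fibration over $B\pi$ with fiber $BX=BG\twocom\times BDI(4)^s$, for
some $G$ and $s$. Restriction to the fiber identifies $H^*BX$ with the quotient of $H^*Y$ by the
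generators of degree $1$.
\end{Lem}
\begin{proof}
Let $t_1,\dots,t_r$ be the generators of degree $1$, and let $Y'\to Y$ be the covering with group
$\pi$. It is a tower of double coverings, classified by the $t_i$. These classes form a regular
sequence, so the Gysin sequences give $H^*Y'=H^*Y/(t_1,\dots,t_r)$.

In particular $H^1Y'=0$. By \cite[VII.3.2]{BK}, the space $BX=(Y')\twocom$ is simply connected and
$2$-complete, with the same cohomology as $Y'$. This cohomology is polynomial, so the
Eilenberg--Moore spectral sequence shows that $H^*\Omega BX$ is finite. Thus $X$ is a connected
$2$-compact group, and it has the stated form by the classification. The required fibration is the
fiberwise completion of $Y'\to Y\to B\pi$.
\end{proof}

The monodromy of this fibration is only defined $2$-adically. To realize it by automorphisms of a
Lie group, we may have to change the integral form.

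\begin{Lem}\label{integral}
Let $\mathbf D$ be the $\Z_2$-root datum of $G$, let $\pi$ be an elementary abelian $2$-group, and
let $\rho\colon\pi\to\Out(\mathbf D)$ be a homomorphism. Then there is a compact connected Lie
group $G'$ with $\Z_2$-root datum $\mathbf D$ such that $\rho$ factors through $\Out(G')$.
\end{Lem}
\begin{proof}
Let $\widetilde W\subset\Aut(\mathbf D)$ be the preimage of $\rho(\pi)$, a finite group. Put
$L_2=L\otimes\Z_2$ and write
$$ L_2\otimes\Q=V_0\oplus V_1\oplus\dots\oplus V_k, $$
where $V_0$ is fixed by $W$ and $V_i$ is spanned by the set $\Phi_i$ of coroots of the $i$-th
simple factor. The group $\widetilde W$ preserves $V_0$ and permutes the other summands.

We claim that if $g\in\widetilde W$ preserves $V_i$, with $i\ge1$, then it preserves $\Phi_i$. The
$W$-invariant quadratic form $q$ on $V_i$ is unique up to a scalar. As $g$ has finite order and the
only roots of unity in $\Q_2$ are $\pm1$, we have $q\circ g=\pm q$. Let $b\in\Phi_i$. Since $g$
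permutes the coroot lines, $gb=ub'$ with $b'\in\Phi_i$ and $u\in\Z_2^\times$. Hence
$$ u^2=\pm q(b)/q(b')\in\{\pm1,\ \pm2^{\pm1},\ \pm3^{\pm1}\}. $$
The square of a $2$-adic unit is congruent to $1$ mod $8$. So $u=\pm1$, which proves the claim.

Choose one $V_i$ in each $\widetilde W$-orbit on $\{V_1,\dots,V_k\}$, and let $\Phi$ be the union of
all $\widetilde W$-translates of the corresponding sets $\Phi_i$. By the claim, each of
$V_1,\dots,V_k$ contains exactly one translate. Thus $\Phi$ is a crystallographic system of coroots
for $W$, and its elements generate the coroot lines of $\mathbf D$. On $V_0$ the group
$\widetilde W$ acts through an elementary abelian $2$-group, so we can choose a basis of
simultaneous eigenvectors. Let $M$ be the $\Z[\frac12]$-span of this basis and $\Phi$, and put
$L'=M\cap L_2$.

The module $M$ is $\widetilde W$-invariant and is free on a basis of $L_2\otimes\Q$. Hence $L'$ is a
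$\widetilde W$-invariant $\Z$-lattice with $L'\otimes\Z_2=L_2$, and it contains $\Phi$. The root
dual to an element of $\Phi$ takes values in $\Z[\frac12]$ on $M$ and in $\Z_2$ on $L_2$, so it is
integral on $L'$. We have obtained an integral root datum with completion $\mathbf D$, on which
$\widetilde W$ acts by automorphisms. Let $G'$ be the corresponding group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spaces}]
The spaces in the statement have polynomial cohomology by Theorem \ref{disconnected}.

Conversely, take the fibration of Lemma \ref{reduction}, and let $\rho$ be its monodromy. The Weyl
group of $DI(4)$ is irreducible and is not the Weyl group of a Lie group. So an automorphism of the
root datum of $X$ preserves the summand belonging to $G$ and permutes the $s$ other summands. The
group $\pi$ acts trivially on $H^*BX$, because restriction to the fiber is onto. Hence it does not
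permute the copies of $BDI(4)$. The group $\Z_2^\times/\{\pm1\}$ is torsion free, so $\rho$ is
trivial on each copy.

By Lemma \ref{integral} we may now choose $G$ so that $\rho$ factors through $\Out(G)$. Lift $\rho$
to $\Aut(G)$ and form $\Gamma_0=G\rtimes\pi$. Since $\pi$ is a $2$-group, the fiberwise completion
of $B\Gamma_0\to B\pi$ is $(B\Gamma_0)\twocom$ \cite[II.5.1]{BK}. So
$$ (B\Gamma_0)\twocom\times BDI(4)^s\longrightarrow B\pi $$
has fiber $BX$ and monodromy $\rho$. Our fibration is obtained from it by twisting with a class in
$H^2(\pi;\breve Z)$, where $\breve Z$ is a central subgroup of $G$. The same twist can be applied to
the group $\Gamma_0$, by modifying its multiplication with a representing cocycle. This gives a Lie
group extension $\Gamma$ of $\pi$ by $G$ and a mod-$2$ homology equivalence
$Y\to B\Gamma\twocom\times BDI(4)^s$.

Finally $H^*B\Gamma$ is a subring of $H^*Y$, hence a domain. By Theorem \ref{disconnected},
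$\Gamma$ has the required form.
\end{proof}

\section{Polynomial algebras as cohomology rings}\label{steenrod}

It remains to read off the degrees. This uses only Theorem \ref{main}, Proposition
\ref{sufficient} and Lemma \ref{reduction}.

\begin{proof}[Proof of Theorem \ref{types}]
First let $R=\F_2$. Each type in the table is realized by the classifying space of the group next
to it, by Section \ref{tools} and Proposition \ref{sufficient}. Unions are realized by products.

Conversely, let $H^*Y$ be polynomial. By Lemma \ref{reduction}, its quotient by the generators of
degree $1$ is $H^*BG\otimes(H^*BDI(4))^{\otimes s}$. So $H^*BG$ is a domain, and $G$ is a product of
groups of kinds (a), (b) and (c). A factor of kind (a) has the type of its rational cohomology,
which is a union of the types of $S^1$, $SU(n)$ and $Sp(n)$. The factors of kind (b) are in the
table. By Proposition \ref{sufficient}, a factor $PSp(n_1,\dots,n_k)$ of kind (c) has the same type
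as
$$ PSp(n_1)\times Sp(n_2)\times\dots\times Sp(n_k). $$
Here $n_1$ is odd, $PSp(1)=SO(3)$ and $Sp(1)=SU(2)$. This proves the theorem for $\F_2$.

For general $R$, the spaces just constructed realize the same types over $R$. Suppose conversely
that $H^*(Y;R)$ is polynomial. The module $H^n(Y;R)=\Hom_{\F_2}(H_n(Y;\F_2),R)$ maps onto $R^N$ for
every integer $N\le\dim H_n(Y;\F_2)$. It is finitely generated, so $H_n(Y;\F_2)$ is finite
dimensional. Hence $H^*(Y;R)\cong H^*Y\otimes R$ as algebras. Comparing indecomposables, we see that
$H^*Y$ is a quotient of the polynomial $\F_2$-algebra of the same type as $H^*(Y;R)$. Comparing
ranks in each degree, we see that the quotient map is an isomorphism. So the type is realized over
$\F_2$.
\end{proof}

\begin{thebibliography}{DW5}

\bibitem[AW]{AW} J.F. Adams, C.W. Wilkerson, {\it Finite $H$-spaces and algebras over the Steenrod
algebra}, Ann. of Math. {\bf 111} (1980), 95--143.

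\bibitem[AG1]{AG1} K.K.S. Andersen, J. Grodal, {\it The Steenrod problem of realizing polynomial
cohomology rings}, J. Topol. {\bf 1} (2008), 747--760.

\bibitem[AG2]{AG2} K.K.S. Andersen, J. Grodal, {\it The classification of $2$-compact groups},
J. Amer. Math. Soc. {\bf 22} (2009), 387--436.

\bibitem[Be]{Be} D.J. Benson, {\it Polynomial invariants of finite groups}, London Math. Soc.
Lecture Note Ser. {\bf 190}, Cambridge Univ. Press (1993).

\bibitem[B1]{B1} A. Borel, {\it Sur l'homologie et la cohomologie des groupes de Lie compacts
connexes}, Amer. J. Math. {\bf 76} (1954), 273--342.

\bibitem[B2]{B2} A. Borel, {\it Sous-groupes commutatifs et torsion des groupes de Lie compacts
connexes}, T\^ohoku Math. J. {\bf 13} (1961), 216--240.

\bibitem[BS]{BS} A. Borel, J.-P. Serre, {\it Sur certains sous-groupes des groupes de Lie
compacts}, Comment. Math. Helv. {\bf 27} (1953), 128--139.

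\bibitem[Bo]{Bo} N. Bourbaki, {\it Groupes et alg\`ebres de Lie, Chapitre 9}, Masson (1982).

\bibitem[BK]{BK} A.K. Bousfield, D.M. Kan, {\it Homotopy limits, completions and localizations},
Lecture Notes in Math. {\bf 304}, Springer (1972).

\bibitem[CE]{CE} A. Clark, J. Ewing, {\it The realization of polynomial algebras as cohomology
rings}, Pacific J. Math. {\bf 50} (1974), 425--434.

\bibitem[DW1]{DW1} W.G. Dwyer, C.W. Wilkerson, {\it A new finite loop space at the prime two},
J. Amer. Math. Soc. {\bf 6} (1993), 37--64.

\bibitem[DW2]{DW2} W.G. Dwyer, C.W. Wilkerson, {\it Homotopy fixed-point methods for Lie groups and
finite loop spaces}, Ann. of Math. {\bf 139} (1994), 395--442.

\bibitem[DW3]{DW3} W.G. Dwyer, C.W. Wilkerson, {\it The center of a $p$-compact group}, Contemp.
Math. {\bf 181} (1995), 119--157.

\bibitem[DW4]{DW4} W.G. Dwyer, C.W. Wilkerson, {\it Product splittings for $p$-compact groups},
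Fund. Math. {\bf 147} (1995), 279--300.

\bibitem[DW5]{DW5} W.G. Dwyer, C.W. Wilkerson, {\it Normalizers of tori}, Geom. Topol. {\bf 9}
(2005), 1337--1380.

\bibitem[G]{G} R.L. Griess, Jr., {\it Elementary abelian $p$-subgroups of algebraic groups}, Geom.
Dedicata {\bf 39} (1991), 253--305.

\bibitem[K]{K} A. Kono, {\it On the $2$-rank of compact connected Lie groups}, J. Math. Kyoto Univ.
{\bf 17} (1977), 1--18.

\bibitem[M]{M} J.M. M\o ller, {\it $N$-determined $2$-compact groups I, II}, Fund. Math. {\bf 195}
(2007), 11--84, and {\bf 196} (2007), 1--90.

\bibitem[N1]{N1} D. Notbohm, {\it Spaces with polynomial mod-$p$ cohomology}, Math. Proc. Cambridge
Philos. Soc. {\bf 126} (1999), 277--292.

\bibitem[N2]{N2} D. Notbohm, {\it On the $2$-compact group $DI(4)$}, J. Reine Angew. Math.
{\bf 555} (2003), 163--185.

\bibitem[Q1]{Q1} D. Quillen, {\it The spectrum of an equivariant cohomology ring I, II}, Ann. of
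Math. {\bf 94} (1971), 549--602.

\bibitem[Q2]{Q2} D. Quillen, {\it The mod $2$ cohomology rings of extra-special $2$-groups and the
spinor groups}, Math. Ann. {\bf 194} (1971), 197--212.

\bibitem[S]{S} N.E. Steenrod, {\it The cohomology algebra of a space}, Enseign. Math. {\bf 7}
(1961), 153--178.

\bibitem[VV]{VV} A. Vavpeti\v c, A. Viruel, {\it Symplectic groups are $N$-determined $2$-compact
groups}, Fund. Math. {\bf 192} (2006), 121--139.

\bibitem[Y]{Y} J. Yu, {\it Elementary abelian $2$-subgroups of compact Lie groups}, Geom. Dedicata
{\bf 167} (2013), 245--293.

\end{thebibliography}
\end{document}
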